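\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{$K$-theoretic melting crystals and the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}
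\maketitle

\begin{abstract}
We study the $K$-theoretic melting crystal of Motegi and Sakai, a five-vertex
model on plane partitions built from Grothendieck polynomials. We extend the
determinant formula for its partition function to all joint distributions of
the heights. For every positive value of the deformation parameter, we then
determine the limit shape in the liquid region, and prove that the fluctuations
of the two-dimensional surface converge to a Gaussian free field with
position-dependent stiffness. The model is not free-fermionic, but any finite
family of its diagonals can be realized as level lines in a single positive
free-fermion network. As a special case, we obtain the global fluctuations of
Grothendieck random partitions, answering a question of Gavrilova and Petrov.
\end{abstract}

\section{Introduction}

Plane partitions weighted by their volume form a basic model of a random
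surface. The Schur polynomials turn this model into a system of free fermions.
Its partition function is the MacMahon function, its correlation functions are
determinants \cite{OR}, and the fluctuations around its limit shape are given by
the Gaussian free field \cite{Ahn}. The same field appears in many other
free-fermion models, see \cite{Ke,BF,Hu} for example.

Motegi and Sakai \cite{MS} introduced a melting crystal in which the Schur
polynomials are replaced by the Grothendieck polynomials. They expressed its
partition function as a determinant, and obtained a $K$-theoretic MacMahon
function in the limit. Their crystal is an inhomogeneous five-vertex model
depending on a parameter $\beta$, and the particles interact when $\beta\neq0$.
Further determinant formulas for five-vertex partition functions were found in
\cite{BP,GKWZ}, and boundary correlation functions are studied in \cite{CMMOP}.
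For constant or periodic weights, limit shapes were obtained from a variational
principle in \cite{GKW,KP}.

The closest earlier work is due to Gavrilova and Petrov \cite{GP}. They
considered the law of the main diagonal of the crystal, and showed that it is in
general not determinantal. Following a suggestion of Kenyon, they identified this
diagonal with a cross-section of a Schur process, and deduced its limit shape for
homogeneous parameters. They left its fluctuations open, and asked in particular
for the covariance of the Gaussian limit.

In this paper, we pass from the partition function and from a single diagonal to
the whole surface. First, we express every joint distribution of the heights
through one $N\times N$ determinant (Theorem~\ref{exact}). The partition function
in a box computed in \cite{MS} corresponds to a single constraint at the corner.
Second, we take the scaling limit for all $\beta>0$ (Theorem~\ref{main}). The
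liquid part of the limit shape is parametrized explicitly by a point $z$ of the
upper half-plane, and the centered heights converge, without normalization, to
the Gaussian field with covariance
\[
-\frac{1}{2\arg z\,\arg z'}\log\left|\frac{z-z'}{z-\overline{z'}}\right|.
\]
The convergence also holds on diagonals, which answers the question of \cite{GP}.

Gaussian free field limits beyond free fermions are known for weakly interacting
dimers \cite{GMT}, and have recently been obtained for the six-vertex model
\cite{DKLM,OA,ADHLM}. Those results concern flat limit shapes, where the
stiffness is constant. Here the limit shape is curved and the stiffness varies in
space, as in the inhomogeneous free field discussed in \cite{BD}. To our
knowledge, no such limit was known for the five-vertex model away from the
free-fermion point.

The main difficulty is that the Schur processes attached to different diagonals
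do not fit into one Schur process with positive weights. We overcome it by
expanding the wavefunctions in bases attached to lattice paths. These are bases
of factorial type, as in \cite{ABPW}; see \cite{Iw} for the fermionic description
of the Grothendieck polynomials. The diagonals of a plane partition are nested,
and for nested paths all transition weights are positive. We analyze the
resulting network by steepest descent and by the method of Kenyon \cite{OR,Ke}.
It remains to pass from the height function of the network to its level lines.
This step is classical on the scale $\sqrt{\log N}$ \cite{Gu}. We need it on the
scale $1$, and obtain it from the double-dimer loops (cf.\ \cite{Sh}).

This paper is organized as follows. In section 2, we recall the model. In section
3, we derive the joint distributions, and in section 4 we construct the network.
In section 5, we describe the limit shape and state the main theorem. Section 6
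deals with one diagonal, and the proof is completed in section 7. Section 8
discusses what remains open. The steepest descent estimates are proved in the
Appendix.

\section{Grothendieck polynomials and melting crystals}

Let $\lambda=(\lambda_{a,b})_{1\le a,b\le N}$ be a plane partition, i.e., an
array of nonnegative integers which is weakly decreasing in both indices. We use
the coordinates
\[
s=b-a,\qquad T=N-a,
\]
and write $\lambda(s,T)=\lambda_{a,b}$ and $j=j(s,T)=\min(a,b)$. Thus
$\lambda(s,T)$ is the $j$th part of the diagonal $\lambda^{(s)}$, and
$\lambda^{(\pm N)}=\emptyset$. We put $s_\pm=\max(\pm s,0)$.

\begin{definition}\cite{MS}
Let $\beta>0$, and let $t_{1-N}\ge\dots\ge t_0>t_1\ge\dots\ge t_N>0$. The
$K$-theoretic melting crystal is the probability measure on plane partitions
proportional to
\begin{align}
W(\lambda)=\prod_{s=1-N}^{N}t_s^{|\lambda^{(s-1)}|-|\lambda^{(s)}|}
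\prod_{a=1}^{N-1}\prod_{b=1}^{N}
(1+\beta t_{b-a})^{\one(\lambda_{a,b}>\lambda_{a+1,b})}.
\label{weight}
\end{align}
\end{definition}
\noindent
The factors of \eqref{weight} are the single variable skew Grothendieck
polynomials of \cite{MS}. Removing the bound on the heights in the Cauchy
identity of that paper gives
\[
\sum_\lambda W(\lambda)=\prod_{i=1}^N(1+\beta t_i)^{N-1}
\prod_{k\le0<i}\frac{1}{1-t_i/t_k}.
\]
For $t_s=q^s$, the first product in \eqref{weight} is $q^{|\lambda|}$, and $W$ is
the weight of \cite{MS} multiplied by the constant
$\prod_{i=1}^N(1+\beta q^i)^{N-i}$. Dividing by this constant and letting
$N\to\infty$ gives the $K$-theoretic MacMahon function
$\prod_{n\ge1}(1+\beta q^n)^{n-1}(1-q^n)^{-n}$. Note that these weights are
nonnegative for all $N$ exactly when $\beta\ge0$. The case $\beta=0$ is the
classical one.

\section{Height operators and joint distributions}

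Fix a closed disc $\DD$ with real diameter $[-r_0,r_1]$, where $t_1<r_1<t_0$ and
$0<r_0<\min(r_1,1/\beta)$. For a function $f$ meromorphic near $\DD$, let $P_-f$
be the sum of its principal parts at the poles in $\DD$, and let $P_+=1-P_-$.

For $|s|\le N$, put $n_s=N-s_+$, and let $\mathcal F_s$ be the space of
antisymmetric functions holomorphic near $\DD^{n_s}$. We write
$f_1\wedge\dots\wedge f_n=\det(f_k(z_i))$. Define the transfer operators
$\mathcal B_s:\mathcal F_{s-1}\to\mathcal F_s$ by
\[
\mathcal B_s\Psi=
\begin{cases}
\Psi(z_1,\dots,z_N)\prod_i(t_s-z_i)^{-1}&(s\le0),\\
\Psi(z_1,\dots,z_{n_s},t_s)\prod_i(z_i-t_s)^{-1}&(s\ge1),
\end{cases}
\]
and let $\Omega=z^{N-1}\wedge\dots\wedge z\wedge1\in\mathcal F_{-N}$. Given
operators $O_r$ on $\mathcal F_{s_r}$ with $s_1\le\dots\le s_m$, we insert them
successively into the product $\mathcal B_N\cdots\mathcal B_{1-N}\Omega$, each in
its own space. The resulting number, divided by the one without insertions, is
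denoted by $\bra O_m\cdots O_1\ket$.

\begin{definition}
A vertex of the slice $s$ is a triple of integers $v=(s,T,c)$ with $T\ge0$. Put
\[
\ell_v=c+T-s,\qquad \phi_v(z)=z^{\ell_v}(1+\beta z)^{-T},\qquad
p_v=(z\phi_v)\,P_+\,(z\phi_v)^{-1}.
\]
The height operator $\hat H_v$ on $\mathcal F_s$ is the sum of the operators
$p_v$ acting on the individual variables.
\end{definition}
\noindent
The operator $p_v$ is a projection: it removes from $(1+\beta z)^Tf$ its Taylor
polynomial of degree $\ell_v$. Order the vertices of one slice coordinatewise in
$(T,c)$. For $\ell_u\ge0$ we then have
\begin{align}
p_v\phi_u=0\quad(u\le v),\qquad p_v\phi_u=\phi_u\quad(u>v).
\label{proj}
\end{align}

By a \emph{path} we mean a lattice path in the $(T,c)$-plane with steps $(1,0)$
and $(0,1)$, all but finitely many of which are vertical. A \emph{configuration}
on a path in the slice $s$ is a choice of $n_s$ of its vertices
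$u_1>u_2>\cdots$ with $\ell_{u_k}\ge0$, called particles. Its vector is
$\bigwedge_k\phi_{u_k}$. By \eqref{proj}, this is an eigenvector of $\hat H_v$ for
every $v$ on the path, and the eigenvalue is the number of particles strictly
after $v$. Put $\beta_u=\beta$ if the path enters $u$ horizontally, and
$\beta_u=0$ otherwise.

\begin{lemma}\label{step}
The operator $\mathcal B_s$ maps the vector of a configuration $(u_k)$ in the
slice $s-1$ to a sum over the configurations $(u'_k)$ on the same path in the
slice $s$, with coefficients
\begin{align}
\prod_k\phi_{u_k}(t_s)\prod_k\frac{1}{t_s(1+\beta_{u'_k}t_s)\,\phi_{u'_k}(t_s)}>0.
\label{coeff}
\end{align}
The sum is over $u_k\ge u'_k>u_{k+1}$ if $s\ge1$, and over $u_{k-1}\ge u'_k>u_k$
with $u_0=\infty$ if $s\le0$.
\end{lemma}
\begin{proof}
Write $t=t_s$ and $\tilde\phi=\phi/\phi(t)$. If $u^-$ precedes $u$ on the path,
then $\phi_u/\phi_{u^-}=z/(1+\beta_uz)$. Hence
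\begin{align}
\frac{\tilde\phi_u-\tilde\phi_{u^-}}{z-t}=\frac{\tilde\phi_{u'}}{t(1+\beta_ut)},
\label{telescope}
\end{align}
where $u'$ is the same point $(T,c)$ in the slice $s$, so that
$\phi_{u'}=\phi_u/z$. By row operations, $\mathcal B_s$ maps
$\bigwedge\tilde\phi_{u_k}$ to
$\bigwedge(\tilde\phi_{u_k}-\tilde\phi_{u_{k+1}})/(z-t)$ for $s\ge1$, and to
$\bigwedge(\tilde\phi_{u_{k-1}}-\tilde\phi_{u_k})/(z-t)$ for $s\le0$, where
$\tilde\phi_{u_0}=0$. It remains to sum \eqref{telescope} between consecutive
particles. For $s\le0$ we have $|z|\le r_1<t$ on $\DD$, so the series for the
first particle converges geometrically.
\end{proof}
\noindent
The inequality $r_1<t_0$ likewise makes all the iterated expansions below
absolutely convergent near $\DD^{n_s}$.

Let $X(z)=\prod_{i\ge1}(z-t_i)$ and $Y(z)=\prod_{i\le0}(z-t_i)$, and let
$\mathcal R$ be the $N$-dimensional space spanned by $z^k/X(z)$ $(0\le k<N)$. For
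$v=(s,T,c)$, put
\begin{align}
F_v(z)=\frac{(1+\beta z)^T}{z^{c+T-s+1}}\,\frac{\prod_{i=s+1}^N(z-t_i)}{Y(z)}.
\label{F}
\end{align}

\begin{theorem}\label{exact}
Let $v_r=(s_r,T_r,c_r)$ be vertices with $\ell_{v_r}\ge0$ and
$s_1\le\dots\le s_m$. Then
\begin{align}
\bra\xi_m^{\hat H_{v_m}}\cdots\xi_1^{\hat H_{v_1}}\ket
=\det{}_{\mathcal R}(P_-g_m\cdots g_1),\qquad
g_r=1+(\xi_r-1)F_{v_r}^{-1}P_+F_{v_r}.
\label{det}
\end{align}
If the $(s_r,T_r)$ are sites of the crystal, $c_r\ge0$ and $j_r=j(s_r,T_r)$, then
\begin{align}
\Prob\bigl(\lambda(s_r,T_r)>c_r\text{ for all }r\bigr)
=\bra\one(\hat H_{v_m}\ge j_m)\cdots\one(\hat H_{v_1}\ge j_1)\ket.
\label{joint}
\end{align}
Thus this probability is the sum of the coefficients of
$\xi_1^{h_1}\cdots\xi_m^{h_m}$ in \eqref{det} over all $h_r\ge j_r$.
\end{theorem}
\begin{proof}
We first show \eqref{joint}. Let $e(\lambda^{(s)})$ be the vector with particles
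at the points $(T,\lambda(s,T))$ and, if $s<0$, at the auxiliary points
$(0,-1),\dots,(0,s)$. For $s=-N$ it is $\Omega$. For $s\ge0$ it is the
Grothendieck wavefunction of \cite{MS}, up to a factor independent of $\lambda$.

Apply Lemma~\ref{step} to $e(\lambda^{(s-1)})$, using the path which leaves the
auxiliary particles vertically, leaves the others horizontally, and has no further
horizontal steps between or after them. The new particle in the column $T=N-a$ has
height $\lambda_{a,b}\in[\lambda_{a+1,b},\lambda_{a,b-1}]$, where $b=a+s$,
$\lambda_{a,0}=\infty$ and $\lambda_{N+1,b}=0$. It is entered horizontally exactly
when $a<N$ and $\lambda_{a,b}=\lambda_{a+1,b}$. So \eqref{coeff} is, up to a
constant, the part of \eqref{weight} containing $t_s$. Therefore
$\mathcal B_N\cdots\mathcal B_{1-N}\Omega$ expands as a sum over plane partitions,
with weights proportional to $W(\lambda)$ and intermediate vectors
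$e(\lambda^{(s)})$.

Let $v=(s,T,c)$. If $\lambda(s,T)>c$, then $p_v$ fixes the first $j$ factors of
$e(\lambda^{(s)})$ by \eqref{proj}. If $\lambda(s,T)\le c$, it annihilates all
factors from the $j$th on. In both cases
\[
\one(\hat H_v\ge j)\,e(\lambda^{(s)})=\one(\lambda(s,T)>c)\,e(\lambda^{(s)}),
\]
which proves \eqref{joint}.

For \eqref{det}, note that $\xi^{\hat H_v}$ applies $1+(\xi-1)p_v$ to every
factor of a wedge product. We move this operator to the slice $0$, where it
becomes $g=1+(\xi-1)BP_+B^{-1}$ with $B=X/(YF_v)$. For $s\le0$ this is a
conjugation by $\prod_{i=s+1}^0(z-t_i)^{-1}$. For $s>0$, put
$X_s=\prod_{i=1}^s(z-t_i)$. Then $gf\equiv f$ modulo $X_s$, and
$g(X_sf)=X_s(1+(\xi-1)p_v)f$. This gives the claim, since any wedge product of $N$
functions can be written with $N-s$ factors divisible by $X_s$.

The vector in the slice $0$ is proportional to $\bigwedge_k z^k/Y$, and
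$\mathcal B_N\cdots\mathcal B_1$ takes the determinant of $N$ functions modulo
$X$. Multiplying all functions by $Y/X$, we obtain \eqref{det}.
\end{proof}
\noindent
For $m=1$ and $(a,b)=(1,1)$, the theorem gives the law of the largest entry, and
hence the partition function in a box. For several diagonals, we do not claim that
the coefficients of \eqref{det} are nonnegative. We next find a situation where
they are.

\section{Nested paths and free fermions}

Order all vertices by increasing $s$, then by increasing $T$, then by decreasing
$c$. An \emph{edge} $e$ joins a vertex $e^-$ to the vertex $e^+$ of the same slice
obtained by one horizontal or vertical step. We order the edges by attaching a
vertical edge to $e^-$ and a horizontal edge to $e^+$, breaking ties arbitrarily.

\begin{definition}
Sets $V_1,\dots,V_n$ in slices $s_1<\dots<s_n$ are \emph{nested} if there are no
$v\in V_r$ and $v'\in V_{r'}$ with $r<r'$, $T\ge T'$ and $c\le c'$.
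\end{definition}

\begin{proposition}\label{network}
Let $V_1,\dots,V_n$ be nested finite sets of vertices with $1\le T\le N$, $c\ge0$
and $\ell_v\ge0$. There are random integers $H_v$ $(v\in\bigcup V_r)$ such that
$\E\prod_vf_v(H_v)=\bra\prod_vf_v(\hat H_v)\ket$ for all functions $f_v$, the
operators being applied in the above order. For the edges with both ends in some
$V_r$, the variables $\eta_e=H_{e^-}-H_{e^+}\in\{0,1\}$ form a determinantal
process with kernel
\begin{align}
K(e,e')=\frac{1}{(2\pi\ii)^2}\oint\!\!\oint
\frac{F_{e^-}(z)}{F_{e'^+}(w)}\frac{dz\,dw}{zw(z-w)}.
\label{kernel}
\end{align}
Both contours are close to $\partial\DD$. The $z$-contour is the inner one if $e$
is later than $e'$, and the outer one otherwise.
\end{proposition}
\begin{proof}
Take $M$ larger than all the coordinates $c$. Start with the path whose only
horizontal part goes from $(0,M)$ to $(N,M)$. Then $\Omega$ is the vector of a
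configuration on it. A \emph{flip} replaces a corner $(T-1,c+1)$ of the path by
$(T,c)$. In every slice we have
\[
\phi_{(T-1,c+1)}=\phi_{(T,c)}+\beta\,\phi_{(T,c+1)},
\]
so a flip is a change of basis with nonnegative coefficients. It does not change
the number of particles after any other vertex of the path.

Apply the operators $\mathcal B_s$ in turn. On reaching the slice $s_r$, create by
flips, in the above order, all new points $(T',c')$ such that $1\le T'\le T$ and
$c\le c'<M$ for some $(T,c)\in V_r$. Because the sets are nested, every point of
$V_r$ is created at this stage. By Lemma~\ref{step}, we have expanded
$\mathcal B_N\cdots\mathcal B_{1-N}\Omega$ as a sum over sequences of
configurations with nonnegative weights. Normalize these weights, and let $H_v$ be
the number of particles after $v$ when $v$ is created. This proves the first
claim.

An edge lies on the path when the vertex attached to it is created, and $\eta_e$
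is then the occupation number of $e^+$. Since $F_{e^+}/F_{e^-}$ equals $1/z$ or
$(1+\beta z)/z$, Cauchy's formula gives
\[
F_{e^-}^{-1}P_+F_{e^-}-F_{e^+}^{-1}P_+F_{e^+}=\varphi_e\otimes\varphi_e^*,\qquad
\varphi_e=\frac{1}{zF_{e^+}},\quad
\varphi_e^*(f)=\frac{1}{2\pi\ii}\oint F_{e^-}f\,\frac{dz}{z}.
\]
By \eqref{det}, $\E\prod_e(1+\zeta_e\eta_e)$ is the determinant on $\mathcal R$ of
$P_-$ times the ordered product of the operators
$1+\zeta_e\varphi_e\otimes\varphi_e^*$. Put $Q_{ee'}=\varphi_e^*(P_-\varphi_{e'})$.
Put $J_{ee'}=\varphi_e^*(\varphi_{e'})$ if $e$ is later than $e'$, and $J_{ee'}=0$
otherwise. As $J$ is strictly triangular, the determinant equals
$\det(1+(1-\zeta J)^{-1}\zeta Q)=\det(1+\zeta(Q-J))$, and $Q-J$ is the kernel
\eqref{kernel}.
\end{proof}

For a single slice $s$, we may use the vertical paths $T=0,1,\dots,N$ instead. The
vectors of their configurations are the Schur polynomials $s_\mu(z)$, multiplied
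by the Vandermonde determinant and by $\prod_i(1+\beta z_i)^{-T}$. By the Cauchy
and Pieri identities, the variables $H_v$ of this slice have the joint law of
\begin{align}
H_{(s,T,c)}=\#\{k\ge1:\mu_k(T)+n_s-k>c+T-s\}.
\label{H}
\end{align}
Here $\mu(0)\subset\dots\subset\mu(N)$ is the Schur process in which consecutive
partitions differ by vertical strips, with weight
\begin{align}
s_{\mu(0)}(t_k^{-1}:k\le-s_-)\;\beta^{|\mu(N)|-|\mu(0)|}\;s_{\mu(N)}(t_i:i>s_+).
\label{schur}
\end{align}
We use \eqref{H} to define $H_v$ for all $c\in\mathbb Z$ in this process. Since
$H_{(s,T,c)}\ge j(s,T)$ means $\mu_j(T)>c$, \eqref{joint} shows that the diagonal
$(\lambda(s,T))_T$ has the law of $(\mu_{j(s,T)}(T))_T$. For $s=0$, this is the
cross-section of \cite{GP}.

\section{Limit shape}

From now on $N\to\infty$ and $t_s=t(s/N)$, where
\begin{align}
t(u)=xe^{-Au}\quad(u>0),\qquad t(u)=y^{-1}e^{-Au}\quad(u\le0).
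\label{profile}
\end{align}
Here $A\ge0$, $x,y>0$ and $xy\le1$, with $xy<1$ if $A=0$. The crystal of
\cite{MS} with $q=e^{-A/N}$ is the case $x=y=1$.

We write $p=(\sigma,\tau,\gamma)$ for a rescaled vertex $v/N$. For $z$ in the
upper half-plane $\HH$, put
\[
S_p(z)=(\sigma-\tau-\gamma)\log z+\tau\log(1+\beta z)
+\int_\sigma^1\log(z-t(u))\,du-\int_{-1}^0\log(z-t(u))\,du,
\]
with principal branches. Then $\log F_v=NS_p+O(1)$ on compact subsets of $\HH$.
Let $I_x$ be the closure of $t((\sigma_+,1])$, and let $I_y=t([-1,-\sigma_-])$.
The equation $S_p'(z)=0$ reads
\begin{align}
\gamma+\frac{\tau}{1+\beta z}
=\int_\sigma^1\frac{t(u)\,du}{z-t(u)}-\int_{-1}^0\frac{t(u)\,du}{z-t(u)}.
\label{crit}
\end{align}

We call $p$ \emph{liquid} if $|\sigma|<1$, $0<\tau<1$, $\gamma>0$ and
\eqref{crit} has a solution $z_p\in\HH$. This solution is unique and simple.
Indeed, the form $d\log F_v$ has simple poles on the circle
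$\mathbb R\cup\{\infty\}$, and its residues change sign at most four times. There
is a real zero between neighboring poles of the same sign, so there are at most
two nonreal zeros, and Hurwitz's theorem applies. In particular, the liquid points
form an open set.

For fixed $\sigma$, \eqref{crit} expresses $(\tau,\gamma)$ as a smooth function of
$z$. For fixed $z$, it defines a curve along which
\begin{align}
\frac{d\tau}{d\sigma}=-\frac{t\,|1+\beta z|^2}{\beta|z-t|^2}<0,\qquad
\frac{d\gamma}{d\sigma}=\frac{t(1+\beta t)}{\beta|z-t|^2}>0,\qquad t=t(\sigma).
\label{char}
\end{align}
Consequently, distinct points of a nested family have distinct critical points.

In the next lemma, $p=v/N$ or $p=e^-/N$ stays in a compact set of liquid points,
and the estimates are uniform. Two edges lie either in the same slice, or in two
members of a fixed nested family of compact sets in planes
$\sigma_1<\dots<\sigma_n$, with $s_r=\lfloor N\sigma_r\rfloor$. We put
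$\theta_p=\arg z_p$, $z^+_e=z_p$, $z^-_e=\overline{z_p}$, and
\begin{align}
\pi\vartheta(p)=\Im\int_{\sigma_+}^1\frac{t(u)\,du}{t(u)-z_p}
=\Im\left[\int_{-1}^{-\sigma_-}\frac{z_p\,du}{t(u)-z_p}
+\frac{\tau\beta z_p}{1+\beta z_p}\right].
\label{vartheta}
\end{align}
The two expressions agree by \eqref{crit}.

\begin{lemma}\label{asym}
{\rm(i)} We have $\E H_v=\frac N\pi\Im S_p(z_p)+N-s_-+O(1)$. In the process
\eqref{schur}, $\Cov(H_v,|\mu(T')|)\le N\vartheta(p)+O(\sqrt N)$ for all $T'$.

{\rm(ii)} For vertical edges of one column at distance $1\le m\le N^{1/10}$,
\[
K(e,e)=\frac{\theta_p}{\pi}+O(N^{-1/2}),\qquad
K(e,e')K(e',e)=\frac{\sin^2m\theta_p}{\pi^2m^2}+O(N^{-1/2}).
\]

{\rm(iii)} After conjugating $K$ by the function $\exp(N\Re S_p(z_p))$, we have
$|K(e,e')|\le C/(1+|e-e'|)$. If $|e-e'|\ge\epsilon N$ for a fixed $\epsilon>0$,
then
\begin{align}
NK(e,e')=\sum_{\varepsilon,\varepsilon'=\pm}
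\frac{A^\varepsilon_eB^{\varepsilon'}_{e'}}{z^\varepsilon_e-z^{\varepsilon'}_{e'}}+o(1).
\label{far}
\end{align}
Here $A^-_e,B^-_e$ are the complex conjugates of $A^+_e,B^+_e$, and
$A^+_eB^+_e=\frac{\ii}{2\pi}\partial_ez_p$, where $\partial_e$ is the derivative in
the direction of $e$. For each slice and direction, $A^+_ee^{-\ii N\Im S_p(z_p)}$
and $B^+_ee^{\ii N\Im S_p(z_p)}$ are bounded and equicontinuous functions of $p$.
\end{lemma}
\noindent
The proof is given in the Appendix. Let $\Phi(p)=\Im S_p(z_p)+\pi\tau$. By (i),
\begin{align}
\E H_v-j(s,T)=N\Phi(p)/\pi+O(1),
\label{mean}
\end{align}
so the surface of the crystal should be $\Phi=0$. Since $S'_p(z_p)=0$, we have
\begin{align}
\partial_\sigma\Phi=\theta_p-\arg(z_p-t(\sigma))<0,\quad
\partial_\tau\Phi=\pi-\theta_p+\arg(1+\beta z_p)>0,\quad
\partial_\gamma\Phi=-\theta_p<0.
\label{grad}
\end{align}

\begin{proposition}\label{shape}
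For every $z\in\HH$, there is exactly one liquid point $p$ with $z_p=z$ and
$\Phi(p)=0$. The map $z\mapsto(\sigma,\tau)$ is a homeomorphism from $\HH$ onto an
open subset $\mathcal L$ of the rescaled base $\{0<\tau<1,\ \tau-1<\sigma<\tau\}$.
\end{proposition}
\begin{proof}
The function $\Im S_p/\pi$ is bounded and harmonic. Going leftwards along the real
axis from $+\infty$, its boundary values move monotonically between the successive
values
\[
0,\qquad\sigma_--1,\qquad-\sigma,\qquad-\tau-\gamma,\qquad-\gamma.
\]
Let $h$ be its value at a critical point in $\HH$. By the maximum principle, the
four sectors at that point lead to four boundary points where the values are
alternately above and below $h$. For $\tau\ge0$, this forces
\begin{align}
\max(\sigma_--1,\,-\tau-\gamma)<h<\min(-\sigma,\,\max(0,-\gamma)).
\label{saddle}
\end{align}

Now fix $z$ and follow the curve \eqref{char}. The imaginary part of \eqref{crit}
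shows that $\tau>0$ at $\sigma=-1$ and $\tau<0$ at $\sigma=1$. By \eqref{saddle},
$\Phi=\pi(h+\tau)$ is positive at $\sigma=-1$, and negative where $\tau=0$. By
\eqref{char} and \eqref{grad}, it is strictly decreasing. So it has exactly one
zero with $\tau>0$, which depends continuously on $z$. At this zero $h=-\tau$, and
\eqref{saddle} gives $\gamma>0$ and $\sigma<\tau<1-\sigma_-$.

For given $(\sigma,\tau)$, there is at most one liquid zero of $\Phi$. This follows
from \eqref{mean} and $\partial_\gamma\Phi<0$, because $H_v$ is weakly decreasing
in $c$. Hence $z\mapsto(\sigma,\tau)$ is injective, and invariance of domain
completes the proof.
\end{proof}

We call $\mathcal L$ the liquid region, and write $z(\sigma,\tau)$ and
$\chi(\sigma,\tau)$ for the corresponding values of $z$ and $\gamma$. By
\eqref{grad}, $\chi$ is locally strictly decreasing in $\sigma$ and strictly
increasing in $\tau$. Define
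\[
G(z,z')=-\frac{1}{2\pi^2}\log\left|\frac{z-z'}{z-\overline{z'}}\right|,\qquad
\mathcal G(\sigma,\tau;\sigma',\tau')=\frac{\pi^2\,G(z,z')}{\arg z\,\arg z'},
\]
where $z=z(\sigma,\tau)$ and $z'=z(\sigma',\tau')$. Put
$\bar\lambda=\lambda-\E\lambda$. The following is the main result of this paper.

\begin{theorem}\label{main}
Let $\beta>0$, and let the parameters be given by \eqref{profile}.

{\rm(i)} Uniformly for $(s,T)/N$ in compact subsets of $\mathcal L$,
\[
\E\bigl(\lambda(s,T)-N\chi(s/N,T/N)\bigr)^2\asymp\log N,
\]
and $\bar\lambda(s,T)$ divided by its standard deviation tends in law to a standard
Gaussian.

{\rm(ii)} Let $\sigma_1<\dots<\sigma_n$, and let $g_r$ be continuous with compact
support in $\{\tau:(\sigma_r,\tau)\in\mathcal L\}$. The variables
$\frac1N\sum_Tg_r(T/N)\,\bar\lambda(\lfloor N\sigma_r\rfloor,T)$ converge jointly
in law to a centered Gaussian vector with covariances
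\[
\iint g_r(\tau)g_{r'}(\tau')\,\mathcal G(\sigma_r,\tau;\sigma_{r'},\tau')\,d\tau\,d\tau'.
\]

{\rm(iii)} Let $f$ be continuous with compact support in $\mathcal L$. Then
$\frac1{N^2}\sum_{s,T}f(s/N,T/N)\,\bar\lambda(s,T)$ converges in law to a centered
Gaussian with variance
$\iint_{\mathcal L\times\mathcal L}f(\xi)f(\xi')\,\mathcal G(\xi;\xi')\,d\xi\,d\xi'$.
\end{theorem}
\noindent
In other words, $\frac{\arg z}{\pi}\bar\lambda$ converges to the Gaussian free field
on $\HH$ with covariance $G$. By \eqref{grad}, the displacement of the surface
along the axis $(1,1,1)$ of the crystal is this field multiplied by
$\pi/(\pi+\arg(1+\beta z))$. The factor equals $1$ for free fermions, and is not
constant for $\beta>0$. Its reciprocal is harmonic, in agreement with the trivial
potential property of the five-vertex surface tension \cite{KP}.

\begin{example}
For the crystal of \cite{MS}, equation \eqref{crit} is
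\[
\gamma+\frac{\tau}{1+\beta z}
=\frac1A\log\frac{(z-e^{-A})(z-e^{A})}{(z-e^{-A\sigma})(z-1)},
\]
where the logarithm is taken factor by factor. For $A=0$, the diagonal $s=0$ has
the homogeneous Grothendieck measure of \cite{GP}, whose parameter $\beta$ is our
$-\beta$. Theorem~\ref{main}(ii) gives its global fluctuations, with
$\gamma+\tau/(1+\beta z)=x/(z-x)+1/(1-yz)$.
\end{example}

\section{Fluctuations on one diagonal}

In this section, we work in the Schur process \eqref{schur} of one slice. We write
$L=\log N$. The letters $C$ and $\delta$ denote positive constants, which are
uniform on compact sets of liquid points.

\begin{lemma}\label{bernoulli}
The number of particles $\mu_k(T)+n_s-k$ $(k\le n_s)$ in any interval or half-line
has the law of a sum of independent Bernoulli variables.
\end{lemma}
\begin{proof}
By the Jacobi--Trudi formula, the probability of a set $I$ of particles is
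proportional to $\det U_I\det V_I$, where $U$ and $V$ have $n_s$ rows and
nonnegative maximal minors. We truncate the matrices, add $n_s$ zero columns on the
left, and multiply by the strictly totally positive matrix
$(\epsilon^{(i-k)^2})$. By a limiting argument, we may thus assume that they are
finite and that all maximal minors are positive.

Let $U_2,V_2$ consist of the columns in the interval, and $U_1,V_1$ of the others.
Put $M=V_2^{\mathsf T}(U_1V_1^{\mathsf T})^{-1}U_2$. For any square matrix $\Xi$
indexed by the interval,
\[
\det(U_1V_1^{\mathsf T}+U_2\Xi V_2^{\mathsf T})=\det(U_1V_1^{\mathsf T})\det(1+\Xi M).
\]
By the Cauchy--Binet formula, the left hand side is a nonnegative combination of
the minors of $\Xi$. No signs occur, because the columns of the interval are
consecutive. Hence all minors of $M$ are nonnegative, and so its eigenvalues are
real and nonnegative \cite{Pi}. The generating function of the number of particles
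is proportional to $\det(1+\xi M)$, and the lemma follows.
\end{proof}

Next we recall the double-dimer loops. Expand the two Schur polynomials in
\eqref{schur} by the branching rule. We get a sequence of partitions from
$\emptyset$ to $\emptyset$, in which neighbors differ by horizontal or vertical
strips. The counting functions $h_\mu(i)=\#\{k:\mu_k-k>i\}$ of these partitions
form a function $H$ on a triangulated strip, which extends \eqref{H}. Indeed,
$\mu/\kappa$ is a horizontal strip exactly when $h_\mu(i)-h_\kappa(i)$ and
$h_\mu(i)-h_\kappa(i+1)$ lie in $\{0,1\}$ for all $i$. It is a vertical strip
exactly when $h_\mu(i)-h_\kappa(i)$ and $h_\kappa(i-1)-h_\mu(i)$ do. So each edge
of the triangulation allows two consecutive increments, and the weight is the
exponential of a linear function of $H$.

Let $H^\circ$ be an independent copy of $H$, and let $\Sigma=H+H^\circ$. Every
triangle has zero or two edges on which the increment of $\Sigma$ is odd. These
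edges are therefore crossed by finitely many disjoint simple loops $\Gamma$, which
are determined by $\Sigma$. We have
\begin{align}
H,\ H^\circ=\tfrac12\Sigma\pm\tfrac12\sum_\Gamma\epsilon_\Gamma\one_{\mathrm{int}\,\Gamma},
\qquad\epsilon_\Gamma\in\{-1,1\}.
\label{loops}
\end{align}
Every choice of signs gives an admissible pair of the same weight. So, given
$\Sigma$, the signs are independent and uniform. Let $\mathcal N_v$ be the number
of loops surrounding $v$, and $\mathcal N_{vv'}$ the number surrounding both $v$
and $v'$. Then
\begin{align}
\Cov(H_v,H_{v'})=\tfrac12\E\mathcal N_{vv'}\ge0,\qquad
\E\,2^{-\mathcal N_v}=\bigl|\E e^{\ii\pi H_v/3}\bigr|^2\le e^{-\Var H_v},
\label{loopcov}
\end{align}
where the last inequality uses Lemma~\ref{bernoulli}. The centered heights of the
column $T'$ sum to the centered $|\mu(T')|$. Thus Lemma~\ref{asym}(i) bounds a sum
of nonnegative terms:
\begin{align}
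\sum_{c'\in\mathbb Z}\Cov(H_v,H_{(s,T',c')})\le N\vartheta(p)+O(\sqrt N).
\label{volume}
\end{align}

\begin{lemma}\label{logbound}
We have $\Cov(H_v,H_{v'})\le C+C\log_+\frac{N}{1+|v-v'|}$ and
$\Var H_v\ge\delta L$.
\end{lemma}
\begin{proof}
Suppose that $c\ge c'$. Let $\bar H$ be the average of $H$ over the $\delta N$
vertices above $v$ in its column, and $\bar H'$ the average over the $\delta N$
vertices below $v'$. By \eqref{volume}, the covariance of either average with any
of the heights in question is $O(1)$. Now $H_v-\bar H$ and $\bar H'-H_{v'}$ are
sums of variables $\eta_e$ with coefficients in $[0,1]$, over disjoint sets of
edges. Since $\Cov(\eta_e,\eta_{e'})=-K(e,e')K(e',e)$, Lemma~\ref{asym}(iii)
bounds their covariance by $C\sum_{k,l\le\delta N}(1+|v-v'|+k+l)^{-2}$. This is
the first claim.

For the second, take $v'=v$, and let $u$ be the vertex $m=\lfloor N^{1/10}/2\rfloor$
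steps above $v$. By \eqref{loopcov} and \eqref{volume},
\[
\Var H_v\ge\Cov(H_v,H_v-H_u)=\Cov(H_v-\bar H',H_v-H_u)+O(1).
\]
The edges more than $m$ steps below $v$ contribute $O(1)$ by
Lemma~\ref{asym}(iii). The others contribute at least $\delta\log m-C$ by
Lemma~\ref{asym}(ii).
\end{proof}

We now compare the crystal with the free-fermion height. Realize the diagonal as
$\lambda(s,T)=\mu_j(T)$. For $(s,T)/N$ in a compact subset of $\mathcal L$, put
$c_T=\lfloor N\chi(s/N,T/N)\rfloor$, $v_T=(s,T,c_T)$ and
$\rho_T=\theta_{v_T/N}/\pi$. Define
\[
Y_T=\lambda(s,T)-c_T-\rho_T^{-1}(H_{v_T}-j).
\]

\begin{proposition}\label{replace}
We have $\E Y_T^2\le CL^{1/2}$ and, for $T\ne T'$,
\[
|\Cov(Y_T,Y_{T'})|\le CL^{-1/2}\Bigl(1+\log\frac{N}{|T-T'|}\Bigr).
\]
Moreover, $\lambda(s,T)$ differs from its truncation to
$[c_T-\epsilon N,c_T+\epsilon N]$ by $o(1)$ in $L^2$, for every fixed $\epsilon>0$.
\end{proposition}
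\begin{proof}
By \eqref{mean} and \eqref{grad}, $\E H_{v_T}=j+O(1)$, and the mean height
decreases linearly over $\delta N$ steps on both sides of $v_T$. Bernstein's
inequality and Lemmas~\ref{bernoulli} and \ref{logbound} give
\[
\Prob(|\lambda(s,T)-c_T|>k)\le C\exp(-\delta\min(k^2/L,k))\qquad(k\le\delta N).
\]
Also $0\le\lambda(s,T)\le|\mu(T)|$, and by the Cauchy identity each moment of
$|\mu(T)|$ grows polynomially in $N$. This proves the last claim, and shows that
$\E Y_T^4\le CL^2$.

Let $R=\lfloor L^{3/4}\rfloor$, and let $V$ be the window of vertices $(s,T,c)$
with $|c-c_T|\le R$. Consider the event
\[
|H_{v_T}-j|\le\rho_TR/4,\qquad
|H_{(s,T,c)}-H_{v_T}+\rho_T(c-c_T)|\le\rho_TL^{1/4}/2\quad\text{on }V.
\]
By Lemma~\ref{asym}(ii), the variables in the second condition have mean $o(1)$
and variance $O(\log R)$. By Lemma~\ref{bernoulli} and Bernstein's inequality, the
event fails with probability at most $C\exp(-\delta L^{1/4})$. On the event, the
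height drops below $j$ inside $V$. So $Y_T$ is determined by $H|_V$, and
$|Y_T|\le L^{1/4}$. Let $\tilde Y$ be equal to $Y_T$ on the event and to $0$
otherwise. It is a function of $H|_V$, and $\|Y_T-\tilde Y\|_2\le CL^{-1}$. This
proves the first claim.

Define $V'$ and $\tilde Y'$ in the same way for $T'$, and write $v=v_T$,
$v'=v_{T'}$. Let $\mathcal A$ be the set of loops surrounding all of $V$ and no
point of $V'$, and define $\mathcal A'$ symmetrically. At most $2R$ loops cross a
window, so $|\mathcal A|\ge\mathcal N_v-\mathcal N_{vv'}-4R$. By \eqref{loopcov}
and Lemma~\ref{logbound}, we have $\mathcal N_v\ge\Var H_v\ge\delta L$ outside an
event of probability $N^{-\delta}$. By Markov's inequality, the event
\begin{align}
|\mathcal A|\ge\delta L,\qquad|\mathcal A'|\ge\delta L,
\label{good}
\end{align}
with a smaller $\delta$, thus fails with probability at most
$C(1+\E\mathcal N_{vv'})/L$. It is determined by $\Sigma$.

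Condition on $\Sigma$, and assume \eqref{good}. A loop crossing $V$ lies inside the
loops of $\mathcal A$, and so surrounds no point of $V'$. The same holds with the
windows exchanged. Hence the only loops which affect both windows are the
$\mathcal N_{vv'}$ loops surrounding both of them entirely. Let $B$ be half the sum
of their signs. Given $B$, the pairs $(H,H^\circ)|_V$ and $(H,H^\circ)|_{V'}$ are
independent.

Let $\psi(B)$ and $\psi'(B)$ be the conditional means of $\tilde Y$ and
$\tilde Y'$. The loops of $\mathcal A$ shift $H|_V$ by a binomial variable with at
least $\delta L$ trials. Its law changes by $O(L^{-1/2})$ in total variation under
a unit shift. As $|\tilde Y|\le L^{1/4}$, we get
$|\psi(B+1)-\psi(B)|\le CL^{-1/4}$, and likewise for $\psi'$. Passing from $H$ to
$H^\circ$ reverses all signs. Therefore
\[
\bigl|\E[(\tilde Y-\tilde Y^\circ)(\tilde Y'-\tilde Y'^\circ)\mid\Sigma]\bigr|
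=\bigl|\E[(\psi(B)-\psi(-B))(\psi'(B)-\psi'(-B))\mid\Sigma]\bigr|
\le CL^{-1/2}\mathcal N_{vv'}.
\]
Outside \eqref{good}, the left hand side is at most $4L^{1/2}$. Taking expectations
gives $|\Cov(\tilde Y,\tilde Y')|\le CL^{-1/2}(1+\E\mathcal N_{vv'})$. Now use
\eqref{loopcov} and Lemma~\ref{logbound}.
\end{proof}

Fix $\sigma$, and let $s=\lfloor N\sigma\rfloor$. Let $(\tau_-,\tau_+)$ be a
component of $\{\tau:(\sigma,\tau)\in\mathcal L\}$, and let $\mathcal C$ be the
graph of $\chi(\sigma,\cdot)$ over it. Let $\mathcal U$ be the component containing
$\mathcal C$ of the set of liquid points in this plane. We call a measure
\emph{admissible} if it is the sum of a measure $g(\tau)d\tau$ on $\mathcal C$ and
a measure $\tilde g\,d\tau\,d\gamma$ on $\mathcal U$, with continuous compactly
supported densities. For such $\nu$, put
\[
H[\nu]=\frac1N\sum_Tg(T/N)(H_{v_T}-\E H_{v_T})
+\frac1{N^2}\sum_v\tilde g(v/N)(H_v-\E H_v),
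\]
and $\mathcal E(\nu)=\iint G(z_p,z_{p'})\,d\nu(p)\,d\nu(p')$. By
Lemma~\ref{logbound}, $\Var H[\nu]$ is bounded.

\begin{proposition}\label{variance}
There are admissible probability measures $\nu_k$ on $\mathcal C$ with
$\mathcal E(\nu_k)\to0$. For every admissible $\nu$, we have
$\Var H[\nu]\to\mathcal E(\nu)$.
\end{proposition}
\begin{proof}
By \eqref{far}, for edges at macroscopic distance,
\begin{align}
N^2\Cov(\eta_e,\eta_{e'})=\partial_e\partial_{e'}G(z_p,z_{p'})
+(\text{oscillating terms})+o(1).
\label{edgecov}
\end{align}
Each oscillating term contains a factor $e^{\pm2\ii N\Im S_p(z_p)}$ for one of the
two edges. Its phase changes by $\mp2\theta_p+o(1)$ in a vertical step, and by
$\pm2(\arg(1+\beta z_p)-\theta_p)+o(1)$ in a horizontal step. These numbers stay
away from $2\pi\mathbb Z$, so such terms average to zero along horizontal and
vertical segments.

Given four distinct points of $\mathcal U$, join $p_1$ to $p_2$ and $p_1'$ to
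$p'_2$ by disjoint paths made of such segments. Summing \eqref{edgecov} shows that
$\Cov(H_{v_1}-H_{v_2},H_{v'_1}-H_{v'_2})$ converges, locally uniformly, to the
corresponding double difference of $G$. Lemma~\ref{logbound} gives uniform
integrability near coinciding points. Integrating against the positive and negative
parts of $\nu$, we obtain the second claim when $\nu$ has total mass zero.

Let $\tau\downarrow\tau_-$. By Proposition~\ref{shape}, $z(\sigma,\tau)$ tends to
the boundary of $\HH$. So its hyperbolic distance $d(\tau)$ from a fixed point of
the curve tends to infinity. Choose a level uniformly in $[k,2k]$, and take the
point of $\mathcal C$ where $d$ first reaches it. Since
$2\pi^2G(z,z')=\log\coth(\mathrm{dist}(z,z')/2)$, the law of this point has energy
$O(1/k)$. It has a bounded density, which we approximate by a continuous one. This
defines $\nu_k$.

We also have $\vartheta\to0$ as $\tau\downarrow\tau_-$. Indeed, the first
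expression in \eqref{vartheta} vanishes at boundary points outside $I_x$, and the
second at those outside $I_y\cup\{-1/\beta\}$. These two sets meet only if
$\sigma=0$ and $xy=1$, at the point $x$. In that case $z\to x$ would force
$\gamma\to\infty$ in \eqref{crit}, whereas $\chi$ decreases as $\tau$ decreases.

Fix $\epsilon>0$. By mollifying some $\nu_k$, choose a probability measure $\nu_0$
with a continuous two-dimensional density and $\mathcal E(\nu_0)\le\epsilon$. Put
$w_k=\limsup_N\Var H[\nu_k]$. Write $H[\nu_k]=H[\nu_0]+H[\nu_k-\nu_0]$, and take
the covariance with $H[\nu_k]$. By \eqref{volume} and the case of mass zero,
\[
w_k\le C(\nu_0)\sup_{\operatorname{supp}\nu_k}\vartheta
+\sqrt{w_k\,\mathcal E(\nu_k-\nu_0)}.
\]
Hence $\limsup_kw_k\le\epsilon$, and so $w_k\to0$. For a general $\nu$ of total
mass $m$, apply the case of mass zero to $\nu-m\nu_k$, and let $k\to\infty$.
\end{proof}

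\section{Gaussian free field}

Let $U_1,\dots,U_n$ be nested compact sets of liquid points in planes
$\sigma_1<\dots<\sigma_n$. We consider the network of Proposition~\ref{network} on
the corresponding vertices.

\begin{lemma}\label{clt}
Let $\psi$ be a smooth vector field in the variables $(\tau,\gamma)$, supported in
the interiors of the sets $U_r$. Let $\psi_e$ be its component along $e$ at
$e^-/N$. All cumulants of order $m\ge3$ of $\frac1N\sum_e\psi_e\eta_e$ tend to
zero.
\end{lemma}
\begin{proof}
For a determinantal process, the $m$th cumulant is a linear combination of the
traces $N^{-m}\Tr(\psi^{m_1}K\cdots\psi^{m_k}K)$ with $m_i\ge1$ and $\sum m_i=m$
\cite{So}. By Lemma~\ref{asym}(iii), such a trace is $O(N^{2-m}\log N)$ for
$k\le2$, and $O(N^{k-m})$ for $k\ge3$. So only $N^{-m}\Tr(\psi K)^m$ remains.

For $m\ge3$, the cyclic product $\prod_i|p_i-p_{i+1}|^{-1}$ is integrable over
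bounded planar sets. We may therefore restrict the sum to edges at mutual distances
at least $\epsilon N$, with an error which vanishes as $\epsilon\to0$, and insert
\eqref{far}. A term containing $A^+_eB^-_e$ or $A^-_eB^+_e$ averages to zero along
the column of $e$, as in \eqref{edgecov}. After symmetrization in the edges, every
other term contains a factor
\[
\sum_{\text{$m$-cycles }\varpi}\ \prod_{i=1}^m\frac{1}{w_i-w_{\varpi(i)}},
\]
where $w_i$ is one of $z^\pm_{e_i}$. As in \cite{Ke}, this sum is zero: it vanishes
as $w_1\to\infty$, and the residues at $w_1=w_i$ cancel in pairs.
\end{proof}

\noindent{\it Proof of Theorem~\ref{main}.}
We have $\lambda(s,T)-c_T=\rho_T^{-1}(H_{v_T}-j)+Y_T$. By Lemmas~\ref{bernoulli}
and \ref{logbound}, $H_{v_T}-j$ is asymptotically normal with variance of order
$L$, and its mean is bounded. Since $\E Y_T^2=o(L)$, this proves (i).

Next we show that the curves of the limit shape are nested. Let $(\sigma,\tau)$ and
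$(\sigma',\tau')$ lie in $\mathcal L$, with $\sigma<\sigma'$ and $\tau\ge\tau'$.
By (i) and the monotonicity of plane partitions,
$\chi(\sigma+\epsilon,\tau)\ge\chi(\sigma',\tau')$ for small $\epsilon>0$. By
\eqref{grad}, it follows that $\chi(\sigma,\tau)>\chi(\sigma',\tau')$. So compact
arcs of the curves $\chi(\sigma_r,\cdot)$ are nested, and so are small
neighborhoods of them.

To prove (ii), split each $g_r$ into finitely many functions $g$, each supported
over one curve $\mathcal C$ as in Proposition~\ref{variance}. Let $Z$ be the
corresponding statistic of $\bar\lambda$, and let $\nu=\pi g(\tau)\,d\tau/\arg z$.
By Proposition~\ref{replace}, $Z-H[\nu]\to0$ in $L^2$ in the Schur process of this
slice.

Fix $\epsilon>0$. Subtract from $\nu$ a multiple of $\nu_k$, with $k$ large, to
make its mass zero. Take a compact arc of $\mathcal C$ containing both supports.
Take connected neighborhoods of all these arcs, so small that their closures are
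liquid, disjoint and nested. Mollifying, we find a smooth measure $\tilde\nu$ of
mass zero in each neighborhood, with $\mathcal E(\nu-\tilde\nu)<\epsilon$. Its
density is the divergence of a smooth vector field $\psi$ supported in the same
neighborhood. By summation by parts and Lemma~\ref{logbound}, $H[\tilde\nu]$
differs from
\[
\tilde Z=\frac1N\sum_e\psi_e(\eta_e-\E\eta_e)
\]
by $o(1)$ in $L^2$. Proposition~\ref{variance} now gives
\begin{align}
\limsup_N\E(Z-\tilde Z)^2\le\epsilon,\qquad\Var\tilde Z\to\mathcal E(\tilde\nu).
\label{approx}
\end{align}

Consider the network on all these neighborhoods. By Proposition~\ref{replace}, we
may truncate each $\lambda(s_r,T)$ in $Z$ to an interval $c_T\pm\lfloor\delta
N\rfloor$ inside the neighborhood. The truncated variable is a constant plus a sum
of indicators $\one(\lambda(s_r,T)>c)$. By \eqref{joint} and
Proposition~\ref{network}, all these indicators, for all $r$ together, have the
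same joint law as the indicators $\one(H_{(s_r,T,c)}\ge j)$ of the network. Thus
all the truncated statistics $Z$ and all the $\tilde Z$ are defined on one
probability space. The estimates \eqref{approx} remain valid there, since each of
them involves only one slice.

By Lemma~\ref{clt}, the $\tilde Z$ are asymptotically jointly Gaussian. For two
different neighborhoods, \eqref{edgecov} and integration by parts show that the
covariance tends to $\iint G\,d\tilde\nu\,d\tilde\nu'$. Letting $\epsilon\to0$
proves (ii).

For (iii), write the statistic as $\frac1N\sum_sZ_s$, where
$Z_s=\frac1N\sum_Tf(s/N,T/N)\bar\lambda(s,T)$. By Lemma~\ref{logbound} and
Proposition~\ref{replace}, $\Var Z_s\le C\|f\|_\infty^2$ uniformly in $s$. Choose
$\sigma_1,\dots,\sigma_n$ independently and uniformly in $(-1,1)$. Then
$\frac2n\sum_rZ_{\lfloor N\sigma_r\rfloor}$ differs from $\frac1N\sum_sZ_s$ by
$O(n^{-1/2})$ in $L^2$, uniformly in $N$. Given the $\sigma_r$, it converges to a
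centered Gaussian by (ii); the same variance bound lets us replace $f(s/N,\cdot)$
by $f(\sigma_r,\cdot)$. By the law of large numbers, the variance of this Gaussian
tends in probability to the one in (iii) as $n\to\infty$. \hfill$\Box$

\section{Conclusion}

We have extended the partition function of the $K$-theoretic melting crystal to
all its joint distributions. For every $\beta>0$, we found the limit shape in the
liquid region and identified the fluctuations as a Gaussian free field. The
interaction enters through the condition $\Phi=0$, which selects a level set of a
free-fermion height function. It makes the stiffness of the surface depend on the
position.

Several questions are not settled here. For $q=e^{-A/N}$, the weights remain
nonnegative in the window $-e^{-A}<\beta<0$. The flips then have negative
coefficients, so our proof does not apply. A limit shape for this sign is
conjectured in the homogeneous case in \cite{GP}. We have also not treated the
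scaling limit with a bound on the heights, nor the behavior on and outside the
boundary of $\mathcal L$. Finally, it would be interesting to use the network of
section 4 to describe the local statistics of the five-vertex model.

\section*{Appendix}

In this Appendix, we prove Lemma~\ref{asym}. By compactness, it suffices to prove
each estimate along a sequence on which the rescaled positions converge.

\medskip\noindent{\it Contours.}
Let $p$ be the limiting point. The function $u=\Re S_p$ is continuous on the sphere
with values in $[-\infty,\infty]$, and is symmetric under conjugation. By
\eqref{saddle}, $\sigma-\tau-\gamma<0$. So $u$ is superharmonic outside
$\{-1/\beta,\infty\}\cup I_x$, and subharmonic outside $\{0\}\cup I_y$. By the
minimum principle, the two sectors at $z_p$ where $u<u(z_p)$ are joined to the
first set by arcs in $\HH$ on which $u<u(z_p)$. In the same way, the other two
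sectors are joined to the second set by arcs on which $u>u(z_p)$. The four
endpoints alternate on the real circle. Hence there is one in each of $\{0\}$,
$I_x$, $I_y$ and $\{\infty,-1/\beta\}$.

Adding the mirror images, we get a closed contour $\mathcal C_-$ of descent and a
closed contour $\mathcal C_+$ of ascent, which we take polygonal and positively
oriented. The contour $\mathcal C_-$ crosses the real axis in $I_x$ and in
$(-\infty,-1/\beta]$, and $\mathcal C_+$ crosses it at $0$ and in $I_y$. If $xy=1$,
we keep the crossings away from the point $x$, which is possible by continuity.

For each $N$, we modify the contours near the saddle so that they pass through the
critical point of the actual vertex, along short segments in the steepest
directions. On these segments we have Gaussian bounds. On a compact set $Q$
avoiding the limiting poles of $F_v^{\pm1}$, upper semicontinuity of the logarithm
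gives $\limsup N^{-1}\sup_Q\log|F_v^{\pm1}|\le\sup_Q(\pm u)$. So the remaining
parts of the contours contribute exponentially small terms.

\medskip\noindent{\it Residues.}
In \eqref{kernel}, move $z$ to the contour $\mathcal C_-$ of $e$, and $w$ to the
contour $\mathcal C_+$ of $e'$. Only the pole $z=w$ is met. If the limiting points
coincide, the two contours cross once in $\HH$, transversally. Otherwise their
saddles are distinct, and we put the contours in general position, with all
crossings away from the saddles.

During a deformation symmetric under conjugation, the real points of the two
contours have to pass each other once. We let this happen in $J=(t_1,t_0)$ if $e$
is not later than $e'$, and in $J=(-1/\beta,0)$ if $e$ is later. The residues form
an integral over the chain swept by the crossing points, and this chain meets the
real axis only in $J$. Thus $K(e,e')$ is the new double integral plus a signed sum
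of terms
\begin{align}
\frac{1}{2\pi\ii}\int_{\overline\zeta}^{\zeta}R(z)\,dz,\qquad
R(z)=\frac{F_{e^-}(z)}{z^2F_{e'^+}(z)}.
\tag{A.1}\label{res}
\end{align}
Here $\zeta$ runs over the crossings in $\HH$, and the arc passes through $J$.

Let $d=|e-e'|$, and let $\Delta s,\Delta T,\Delta c$ be the coordinates of $e-e'$.
Up to bounded shifts, $R$ has order $\Delta s-\Delta T-\Delta c$ at $0$, order
$\Delta T$ at $-1/\beta$ and order $\Delta c$ at $\infty$. On the positive axis it
has only zeros if $\Delta s\le0$, and only poles if $\Delta s\ge0$. Suppose that
$d\to\infty$, and pass to a subsequence on which $d^{-1}\log|R|$ converges to a
function $u_R$. By the minimum principle, $\lim\zeta$ can be joined inside
$\{u_R<u_R(\lim\zeta)\}$ to a point of the real circle carrying positive mass of
$\Delta u_R$. We claim that the arc in \eqref{res} may be moved to cross the real
axis at or next to this point. It suffices to connect the point to $J$ along the
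real circle without passing a pole of $R\,dz$.

Suppose first that $e$ is not later than $e'$. There is no pole on $(0,\infty)$, so
only the point $-1/\beta$ needs attention. It carries positive mass only if
$\Delta T\ge\delta d$, which is impossible within one slice. For different slices,
nestedness then gives $\Delta c\ge\delta N$. So $R\,dz$ is regular at $\infty$, and
we can go through $\infty$.

Suppose next that $e$ is later than $e'$. There is no positive mass on
$(0,\infty)$, so only the point $\infty$ needs attention. It carries positive mass
only if $\Delta c\ge\delta d$. Then the coordinate $T$ of $e^-$ is at least that of
$e'^+$. This follows from the order of the edges within one slice, and from
nestedness for different slices. So $R$ is regular at $-1/\beta$, and we can go
through $-1/\beta$. This proves the claim.

If the limiting points are distinct, $R(\zeta)$ is exponentially small after the
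conjugation in (iii), and so is \eqref{res}. If they coincide, $R(\zeta)$ is
bounded after the conjugation. In this case $u_R$ is a nonzero combination of
$\log|z|$ and $\log|1+\beta z|$, and has no critical point in $\HH$. The arc can
then leave $\zeta$ in a direction of linear decrease, so \eqref{res} is $O(1/d)$.
For bounded $d$ it is $O(1)$.

\medskip\noindent{\it Proof of {\rm(iii)}.}
The function $1/|z-w|$ is integrable on transversal segments. By the Gaussian
bounds, the new double integral is at most
\begin{align}
\frac{C}{N(|z_p-z_{p'}|+N^{-1/2})}.
\tag{A.2}\label{double}
\end{align}
Since $N|z_p-z_{p'}|\ge\delta d$, this proves the uniform bound.

At macroscopic distance, Laplace's method gives \eqref{far}. Let $\omega$ be the
unit tangent of $\mathcal C_-$ at $z_p$, so that
$\omega^2S_p''(z_p)=-|S_p''(z_p)|$. The contour $\mathcal C_-$ leaves the interior
of $\mathcal C_+$ at $z_p$, so the tangent of $\mathcal C_+$ is $\ii\omega$. Hence
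\[
A^+_e=\frac{\omega\,F_{e^-}(z_p)\,e^{-N\Re S_p(z_p)}}{\ii z_p\sqrt{2\pi|S_p''(z_p)|}},
\qquad
B^+_e=\frac{\omega\,e^{N\Re S_p(z_p)}}{z_pF_{e^+}(z_p)\sqrt{2\pi|S_p''(z_p)|}}.
\]
Put $\beta_e=\beta$ for a horizontal edge and $\beta_e=0$ for a vertical one. Then
\[
A^+_eB^+_e=\frac{\ii}{2\pi\,S_p''(z_p)\,z_p(1+\beta_ez_p)}=\frac{\ii}{2\pi}\partial_ez_p,
\]
by differentiating $S'_p(z_p)=0$. The equicontinuity follows because
$F_ve^{-NS_p}$ is holomorphic, bounded above and below on compact subsets of $\HH$,
and independent of $(T,c)$.

\medskip\noindent{\it Proof of {\rm(ii)}.}
Let $e'$ lie $k$ steps above $e$, where $|k|\le N^{1/10}$, and use the contours of
$e$ for both edges. The additional power $w^k$ does not affect the Gaussian bounds,
so the double integral is $O(|z_p|^kN^{-1/2})$. The residue is
$\frac1{2\pi\ii}\int z^{k-1}dz$ from $\overline{z_p}$ to $z_p$. It equals
$\theta_p/\pi$ for $k=0$, and $|z_p|^k\sin(k\theta_p)/(\pi k)$ otherwise. This gives
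(ii).

\medskip\noindent{\it Proof of {\rm(i)}.}
Write $F=F_v$. Differentiating \eqref{det} at $\xi=1$ gives
\begin{align}
\E H_v=\frac{1}{(2\pi\ii)^2}\oint\!\!\oint\frac{F(z)}{F(w)}\frac{dz\,dw}{(z-w)^2}
=\frac{1}{(2\pi\ii)^2}\oint\!\!\oint\frac{F'(z)}{F(w)}\frac{dz\,dw}{z-w},
\tag{A.3}\label{EH}
\end{align}
with $z$ on the outer contour. Near the saddle, $F'/F=O(1+N|z-z_p|)$, so the
deformed double integral is $O(1)$. The residue is $\pi^{-1}$ times the increment
of $\arg F$ from $J=(t_1,t_0)$ to $z_p$. On $J$ we have $\arg F=-\pi(N-s_-)$, and
the formula for the mean follows.

Tilting \eqref{schur} by $\xi^{|\mu(T')|}$ multiplies by $\xi$ the variables
$t_k^{-1}$, and also the parameter $\beta$ in the first $T'$ steps. The law of
$\mu(T)$ is still a Schur measure, and \eqref{EH} holds with the correspondingly
modified $F$ \cite{Ok}. Differentiating at $\xi=1$ inserts the factor
$\Lambda(z)-\Lambda(w)$ into the first integral of \eqref{EH}, where
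\[
\Lambda(z)=\sum_{k\le-s_-}\frac{z}{t_k-z}+\min(T,T')\frac{\beta z}{1+\beta z}.
\]
The pole at $z=w$ is now simple, and no new poles obstruct the deformation. By
\eqref{double}, the deformed double integral is $O(\sqrt N)$. The residue is
$\pi^{-1}\Im\Lambda(z_p)$, which is at most $N\vartheta(p)+O(1)$ by
\eqref{vartheta}. \hfill$\Box$

\end{document}
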